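# A short proof of the critical two-point asymptotics for the four-dimensional weakly self-avoiding walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauerschmidt, Brydges and Slade proved that the critical two-point function of the continuous-time weakly self-avoiding walk on $\mathbb Z^4$ is $c(g)|x|^{-2}(1+O(1/\log|x|))$. Their proof rests on a renormalisation group analysis of a supersymmetric field theory. We prove the full theorem by working directly with paths. The running coupling constant is a non-intersection probability for four walks, and its decay follows from one difference inequality. The only external inputs are standard estimates for simple random walk.

## 1. Introduction

Let $X$ be the continuous-time simple random walk on $\mathbb Z^4$ with generator $\Delta$ (jump rate $8$), and let $L_T(z)$ be its local time at $z$ up to time $T$. For $g>0$ set
$$G_\nu(x)=\int_0^\infty \mathbb E_0\Big[e^{-g\sum_z L_T(z)^2}\,1_{\{X_T=x\}}\Big]e^{-\nu T}dT,\qquad \chi(\nu)=\sum_xG_\nu(x),$$
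and $\nu_c=\inf\{\nu:\chi(\nu)<\infty\}$. We write
$$\langle x\rangle=1+|x|,\qquad S_m(x)=(-\Delta+m^2)^{-1}_{0x},\qquad \bar g(r)=\frac{g}{1+g\log_+r}.$$

**Theorem 1.** *There are $g_0,C>0$ such that for each $g\in(0,g_0)$ there is $a(g)$ with $|a(g)-1|\le Cg$ and*
$$|G_{\nu_c}(x)-a(g)S_0(x)|\le C\,\bar g(\langle x\rangle)\,\langle x\rangle^{-2}\qquad(x\in\mathbb Z^4).$$
*In particular, with $c(g)=(2\pi)^{-2}a(g)=(2\pi)^{-2}(1+O(g))$,*
$$G_{\nu_c}(x)=\frac{c(g)}{|x|^2}\Big(1+O\Big(\frac1{\log|x|}\Big)\Big)\qquad(|x|\to\infty).$$

### Previous results

The last statement is the main theorem of Bauerschmidt, Brydges and Slade [2]. Their proof uses a supersymmetric integral representation, a finite-range covariance decomposition, the renormalisation group map built in the five papers [8], and the critical trajectory built in [3]. Together these take several hundred pages. The later works [4, 15, 18] extend the same method, and I know of no proof by another method.

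For $d\ge5$, decay like $|x|^{2-d}$ follows from the lace expansion [9]. Short proofs are in [5, 17], and the continuous-time model is treated in [7]. The recent approach of [11] also requires $d>4$. The lace expansion reaches $d=4$ for certain long-range walks [10], but there the critical bubble $\sum_xG_{\nu_c}(x)^2$ is finite. Here it is infinite.

### What is new

The contribution is the proof. It uses no field theory, no finite-volume approximation, no renormalisation group map, and no result of [2, 3, 8]. It relies on the repulsion of the walk, and it does not determine the logarithmic exponent of the susceptibility found in [3].

We assume Gaussian bounds on $G_\nu$ and improve them, in three steps.

1. **Decoupling (§3–4).** A lace-type expansion for one walk in an external potential converges in $d=4$. It needs only $\sum_z\langle z-a\rangle^{-2}\langle z-b\rangle^{-2-p}\le C_p\langle a-b\rangle^{-p}$ for $0<p<2$; the divergent bubble is the endpoint $p=2$. As a consequence, the two ends of a long walk are almost independent.
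2. **Decay of the coupling (§5).** A vertex of a diagram with long edges therefore costs $q(r)=2gZ(r)$ instead of $2g$. Here $Z(r)$ is a non-intersection probability for four walks in a ball of radius $r$. These walks themselves meet at rate of order $q$ per scale, which gives $q(r)\le C/\log r$.
3. **Integration in $\nu$ (§6–7).** The derivative $\partial_\nu G_\nu$ is a multiple of $G_\nu*G_\nu$ plus diagrams containing two such vertices. Since $q^2$ is summable over scales, the bounds improve and the theorem follows.

Several ingredients are borrowed. The expansion in §3 is a variant of the inclusion–exclusion form of the lace expansion [14, Chapter 5]. The bootstrap goes back to [16]. The norm in §2 and the use of Taylor expansion with lattice symmetry in §7 follow [5]. Reading the renormalised coupling as an intersection probability goes back to [1, 6], and $Z$ is an analogue of Lawler's probability that a one-sided walk avoids a two-sided one [12]. Differentiating in the mass is the idea behind the Callan–Symanzik equation.

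### Conventions

A small exponent $\kappa\in(0,\frac12]$ is fixed in §5. We always take $g$ sufficiently small, depending on $\kappa$. The constants $c,C>0$ do not depend on $\kappa$, $g$ or $\nu$.

We write $\lambda=2g$, $\delta=\delta_0$, $f\cdot f'=\sum_xf(x)f'(x)$, and $\Lambda_r(x)=\{z:\langle z-x\rangle<r\}$. The symbol $\nabla$ denotes any nearest-neighbour difference operator.

## 2. Preliminaries

### Simple random walk and convolutions

The transition kernel satisfies $|\nabla^kp_t(x)|\le C(t+\langle x\rangle^2)^{-2-k/2}$ for $0\le k\le3$, by Fourier inversion with $0$ or $4+k$ integrations by parts. The local limit theorem gives $p_t(x)\ge ct^{-2}$ for $t\ge\langle x\rangle^2$. Integrating against $e^{-m^2t}dt$ gives, uniformly in $m\ge0$,
$$|\nabla^kS_m(x)|\le C\langle x\rangle^{-2-k},\qquad m^2S_m(x)\le C\langle x\rangle^{-4},\qquad S_m(x)\ge c\langle x\rangle^{-2}\ \text{ if }m\langle x\rangle\le1.\tag{2.1}$$
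Also $S_0(x)=(2\pi)^{-2}|x|^{-2}+O(|x|^{-4})$ [13, Theorem 4.3.1]. So the first statement of Theorem 1 implies the second.

Let $\|f\|=\sum_x|f(x)|+\sup_x\langle x\rangle^4|f(x)|$, and note that $\|m^2S_m\|\le C$. Splitting according to whether $|x-y|\ge|x|/2$ gives
$$\|f*f'\|\le C\|f\|\|f'\|,\qquad \sum_y|f(y)|\langle x-y\rangle^{-p}\le C\|f\|\langle x\rangle^{-p}\quad(p=2,3).\tag{2.2}$$

A *profile* is a function $\psi(y)=c_1\langle y-x\rangle^{-3}+c_2$, with $x\in\mathbb Z^4$ and $c_1,c_2\ge0$.

**Lemma 2.** *Let $\psi$ be a profile.*

*(a) If $p,p'<4<p+p'$, then*
$$\sum_z\langle z-a\rangle^{-p}\langle z-b\rangle^{-p'}\psi(z)\le C_{p,p'}\langle a-b\rangle^{4-p-p'}(\psi(a)+\psi(b)).$$

*(b) If $m\ge0$ and $|\nabla\varphi(y)|\le(1+m\langle y\rangle)^2\psi(y)$ for all $y$, then*
$$|\varphi(a)-\varphi(b)|\le C(1+m\langle a\rangle+m\langle b\rangle)^2\langle a-b\rangle(\psi(a)+\psi(b)).$$

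*Proof.* By symmetry assume $d:=\langle a-x\rangle\le d':=\langle b-x\rangle$.

(a) For constant $\psi$ this is the usual convolution bound: sum separately over $z$ within $|a-b|/2$ of $a$, within $|a-b|/2$ of $b$, and elsewhere. For $\psi=\langle\cdot-x\rangle^{-3}$, the constant case covers the $z$ with $\langle z-x\rangle\ge d/2$. The other $z$ contribute at most $Cd^{1-p}d'^{-p'}\le Cd'^{\,4-p-p'}d^{-3}$, and $\langle a-b\rangle\le2d'$.

(b) Sum the gradient along a lattice path of length at most $C|a-b|$ on which $\langle y-x\rangle\ge cd$. To get such a path, follow the segment from $a$ to $b$, with a detour around $x$ if needed. ∎

### The bootstrap hypothesis

For $\nu>\nu_c$ define
$$m=\chi(\nu)^{-1/2},\qquad \xi=1/m,\qquad h_\nu=(-\Delta+m^2)G_\nu-\delta .$$
Let $\mu(k)=2\sum_i(1-\cos k_i)$ be the Fourier symbol of $-\Delta$.

**Lemma 3.** *We have $-Cg\le\nu_c\le0$, and $m\to0$ as $\nu\downarrow\nu_c$. The function $\nu\mapsto\|h_\nu\|$ is finite and continuous on $(\nu_c,\infty)$. As $\nu\to\infty$, $\|h_\nu\|\to0$ and $1/\hat G_\nu(k)-m^2\to\mu(k)$.*

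*Proof.* The function $c_T=\mathbb E_0e^{-g\sum_zL_T(z)^2}$ is submultiplicative by the Markov property. By Jensen's inequality, $e^{-2gS_0(0)T}\le c_T\le1$. Hence $\nu_c=\inf_TT^{-1}\log c_T\in[-Cg,0]$, and $\chi(\nu)\ge(\nu-\nu_c)^{-1}$.

Let $\nu>\nu'>\nu_c$ and $s>0$. Times $T>s|x|$ contribute at most $e^{-(\nu-\nu')s|x|}\chi(\nu')$ to $G_\nu(x)$. The probability of at least $|x|$ jumps by time $s|x|$ is at most $(8es)^{|x|}$. Taking $s$ small shows that $G_\nu$ decays exponentially. Continuity of $\|h_\nu\|$ follows by monotonicity in $\nu$ and dominated convergence.

Now let $\nu\to\infty$. Since $\sum_zL_T(z)^2\le T^2$, we have $\hat G_\nu(k)=(\nu+\mu(k))^{-1}+O(\nu^{-3})$. Thus $1/\hat G_\nu(k)=\nu+\mu(k)+O(1/\nu)$, and in particular $m^2=\nu+O(1/\nu)$. From $G_\nu\le S_{\sqrt\nu}$ we get $\sum_{x\ne0}\langle x\rangle^4G_\nu(x)=O(\nu^{-2})$. So the probability vector $m^2G_\nu$ tends to $\delta$ in norm, and $\|\Delta G_\nu\|\to0$. ∎

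**In §3–6 we fix $\nu>\nu_c$, write $G=G_\nu$, and assume**
$$\|h_\nu\|\le\epsilon_0.\tag{H}$$
Here $\epsilon_0\in(0,1)$ is an absolute constant. Since $G=S_m+S_m*h_\nu$, (2.1) and (2.2) show that if $\epsilon_0$ is small enough, then $\hat G>0$ and
$$G(x)\le\frac{K}{\langle x\rangle^{2}(1+m\langle x\rangle)^{2}},\qquad|\nabla G(x)|\le \frac{K}{\langle x\rangle^{3}},\qquad G(x)\ge \frac{c}{\langle x\rangle^{2}}\ \text{ if }\langle x\rangle\le\xi,\tag{2.3}$$
with an absolute constant $K$.

### Paths

Let $w_{xy}$ be the measure on paths $\omega$ of finite duration $T$ given by
$$\int F\,dw_{xy}=\int_0^\infty\mathbb E_x\Big[F(X_{[0,T]})\,e^{-g\sum_zL_T(z)^2}1_{\{X_T=y\}}\Big]e^{-\nu T}dT.$$
It has mass $G(x-y)$, and time reversal maps it to $w_{yx}$. Let $L_\omega$ be the local time of $\omega$, and put
$$I_U(\omega,\omega')=\lambda\sum_{z\in U}L_\omega(z)L_{\omega'}(z),\qquad I=I_{\mathbb Z^4}.$$

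The Markov property gives the *cutting identity*
$$\int w_{xy}(d\omega)\int_0^T1_{\{\omega_t=z\}}F(\omega_{[0,t]},\omega_{[t,T]})\,dt=\iint w_{xz}(d\alpha)\,w_{zy}(d\beta)\,e^{-I(\alpha,\beta)}F(\alpha,\beta).\tag{2.4}$$
In particular, $\int L_\omega(z)\,w_{xy}(d\omega)\le G(x-z)G(z-y)$.

A *leg* at $x$ is a path with the probability law $P_x=\chi^{-1}\sum_yw_{xy}$. It satisfies $\int L_\omega(z)\,P_x(d\omega)\le G(x-z)$.

A *potential* is a finitely supported function $A:\mathbb Z^4\to[0,\infty)$. By the fundamental theorem of calculus,
$$1-e^{-A\cdot L_\omega}=\int_0^TA(\omega_t)\,e^{-A\cdot L_{\omega_{[0,t]}}}dt.\tag{2.5}$$

## 3. One walk in a potential

Define
$$G^A(x,y)=\int e^{-A\cdot L_\omega}w_{xy}(d\omega),\qquad Y(A,x)=\int e^{-A\cdot L_\omega}P_x(d\omega)\in[0,1].$$

Fix $A_0=A$ and $x_0=x$. A *chain* of length $n$ consists of sites $x_1,\dots,x_n$ and paths $\omega_i$ from $x_{i-1}$ to $x_i$. We give chains the measure
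$$dQ_n=\prod_{i=1}^nA_{i-1}(x_i)\,e^{-A_{i-1}\cdot L_{\omega_i}}\,w_{x_{i-1}x_i}(d\omega_i),\qquad A_i=\lambda L_{\omega_i}\quad(i\ge1).$$
Integration against $Q_n$ includes summation over the sites. Put $Y_n=Y(A_n,x_n)$.

**Lemma 4.** *Let $p\in\{1,2-\kappa\}$ and let $\psi$ be a profile. Suppose that $F\ge0$ and $\int F\,dw_{ab}\le\langle a-b\rangle^{-p}(\psi(a)+\psi(b))$ for all $a,b$. Then for $n\ge1$,*
$$\int F(\omega_n)\,dQ_n\le2^{1-n}\sum_zA(z)\langle z-x\rangle^{-p}(\psi(x)+\psi(z)).$$
*In particular, the total mass of $Q_n$ decays exponentially in $n$.*

*Proof.* The case $n=1$ is immediate. For $n\ge2$, drop the last exponential and integrate over $(x_n,\omega_n)$. This leaves a function $F'(\omega_{n-1})$ with
$$\int F'\,dw_{ab}\le\lambda\sum_zG(a-z)G(z-b)\langle z-b\rangle^{-p}(\psi(b)+\psi(z))\le\tfrac12\langle a-b\rangle^{-p}(\psi(a)+\psi(b)),$$
by Lemma 2(a) and the smallness of $g$. Now use induction. For the last claim, take $F$ and $\psi$ constant. ∎

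Let $B$ be a second potential. Fix $y$, and write $\phi(a)=G^B(a,y)$ and $b_i=e^{-B\cdot L_{\omega_i}}$. By (2.5) and (2.4),
$$G^{A+B}(x,y)=\phi(x)-\int b_1G^{A_1+B}(x_1,y)\,dQ_1,\qquad Y_0=1-\int Y_1\,dQ_1.$$
So the bounded quantities $\mathcal R_i=G^{A_i+B}(x_i,y)-Y_i\phi(x_i)$ satisfy
$$\mathcal R_0=-\int\big(Y_1[b_1\phi(x_1)-\phi(x_0)]+b_1\mathcal R_1\big)\,dQ_1.$$
Iterate this identity. The remainder tends to zero by Lemma 4, and we obtain
$$G^{A+B}(x,y)=Y(A,x)\phi(x)+\sum_{n\ge1}(-1)^n\int b_1\cdots b_{n-1}Y_n\,[b_n\phi(x_n)-\phi(x_{n-1})]\,dQ_n.\tag{3.1}$$

**Lemma 5 (the two ends decouple).** *Let $r\ge1$ and $\langle x-y\rangle\ge2r$. Let $A$ and $B$ be potentials supported in $\Lambda_r(x)$ and $\Lambda_r(y)$ respectively. Put $[A]=1+\sum_zA(z)\langle z-x\rangle^{-2}$ and $[B]=1+\sum_zB(z)\langle z-y\rangle^{-2}$. Then*
$$|G^{A+B}(x,y)-Y(A,x)Y(B,y)G(x-y)|\le C[A][B]\,r^{1+\kappa}\langle x-y\rangle^{-3}.$$

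*Proof.* Let $\psi=\langle\cdot-y\rangle^{-3}$. The sum over $z$ in Lemma 4 is then at most $C[A]r^{2-p}\psi(x)$.

First use (3.1) with $B=0$. By (2.3) and Lemma 2(b),
$$|G(a-y)-G(b-y)|\le C\langle a-b\rangle(\psi(a)+\psi(b)).$$
Lemma 4 with $p=1$ therefore gives $|G^A(x,y)-Y(A,x)G(x-y)|\le C[A]r\langle x-y\rangle^{-3}$. This bound also holds, trivially, when $\langle x-y\rangle<2r$. Applying it to $B$ and reversing time, we get
$$|\phi(a)-Y(B,y)G(a-y)|\le C[B]\,r\,\psi(a)\qquad\text{for all }a.\tag{3.2}$$
Consequently,
$$|\phi(a)-\phi(b)|\le C(\langle a-b\rangle+[B]r)(\psi(a)+\psi(b)).\tag{3.3}$$

Next we claim that, with $d=\min(\langle a-y\rangle,\langle b-y\rangle)$,
$$\phi(b)\int(1-e^{-B\cdot L_\omega})\,w_{ab}(d\omega)\le C[B]\,r\,\langle a-b\rangle^{-2}d^{-3}.\tag{3.4}$$
Note that $\phi(b)\le Cd^{-2}$. If $d\le2r$, bound the integrand by $1$. If $d>2r$, bound it by $B\cdot L_\omega$. In that case $G(a-z)G(z-b)\le C\langle a-b\rangle^{-2}d^{-2}$ for $z\in\Lambda_r(y)$, and $\sum_zB(z)\le r^2[B]$. This proves (3.4).

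For a path $\omega$ from $a$ to $b$, let $F(\omega)=|e^{-B\cdot L_\omega}\phi(b)-\phi(a)|$. By (3.3) and (3.4),
$$\int F\,dw_{ab}\le C\big(\langle a-b\rangle^{-1}+[B]r\langle a-b\rangle^{-2+\kappa}\big)(\psi(a)+\psi(b)).$$
Split $F$ in proportion to these two terms and apply Lemma 4 to each part. The series in (3.1) is then at most $C[A][B]r^{1+\kappa}\psi(x)$ in absolute value. Finish by using (3.2) at $a=x$. ∎

## 4. Networks

A *network* is a finite multigraph without self-loops, possibly with legs attached to its vertices. The vertices are placed at sites of $\mathbb Z^4$, not necessarily distinct. An edge $\ell$ between sites $x$ and $y$ carries a path with measure $w_{xy}$. We write $G(\ell)=G(x-y)$ and $\langle\ell\rangle=\langle x-y\rangle$. Integrals over a network use the product measure of its edges and legs.

The *arms* of a vertex are the edges and legs attached to it. We use two kinds of *marked* vertex, each with a set $H$ of interacting pairs of arms:

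- a *joint* has two arms, and $H=\{12\}$;
- a *crossing* has four arms, and $H=\{12,13,23,34\}$.

A marked vertex at $x$ with arms $\omega_i$ has the local weight
$$W_r(x)=\prod_{ij\in H}e^{-I_{\Lambda_r(x)}(\omega_i,\omega_j)}.$$
Let $\Gamma(r)$ and $Z(r)$ be the expectations of $W_r$ for a joint and for a crossing, respectively, when all arms are independent legs. Both are nonincreasing in $r$. Put
$$q(r)=\lambda Z(r),\qquad\Gamma=\Gamma(\infty)>0.$$
By (2.4), $-\partial_\nu\chi=\sum_y\int T\,dw_{0y}=\chi^2\Gamma$. Thus
$$\partial_\nu m^2=\Gamma.\tag{4.1}$$

**Lemma 6 (factorisation).** *Suppose that at most three vertices are marked, with $j$ joints and $k$ crossings. Suppose that $r\ge1$, and that every edge at a marked vertex has $\langle\ell\rangle\ge R\ge4r$. Then*
$$\Big|\int\prod_{x\text{ marked}}W_r(x)-\Gamma(r)^jZ(r)^k\prod_\ell G(\ell)\Big|\le C\,\frac{r^{1+2\kappa}}R\prod_\ell K\langle\ell\rangle^{-2}.$$

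*Proof.* There are at most twelve edges at marked vertices. One at a time, replace each such edge $\ell=xy$ by a leg at $x$, a leg at $y$, and the factor $G(\ell)$. When all have been replaced, the integral is exactly the main term. It remains to bound the error in one replacement.

Fix the other paths. The integrand depends on the path $\omega$ of $\ell$ through $e^{-(A+B)\cdot L_\omega}$. Here $A$ is $\lambda1_{\Lambda_r(x)}$ times the sum of the local times of at most three other arms of $x$, and similarly for $B$ at $y$. At an unmarked endpoint the potential is zero. By Lemma 5, the error is at most $C[A][B]\,r^{1+\kappa}R^{-1}\langle\ell\rangle^{-2}$.

Now integrate $[A][B]$ over the other paths, dropping all remaining weights. Inserting $L(z)$, with $z\in\Lambda_r(x)$, on an arm of $x$ multiplies the bound on its mass by at most $C\langle z-x\rangle^{-2}$. This holds by (2.4), because the arm is either a leg or an edge of length at least $4r$. If both $L(z)$ and $L(z')$, with $z'\in\Lambda_r(y)$, are inserted on one edge from $x$ to $y$, then either order of visits costs at most $C\langle z-x\rangle^{-2}\langle z'-y\rangle^{-2}$. Hence $[A][B]$ costs at most
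$$\Big(1+C\lambda\sum_{z\in\Lambda_r(0)}\langle z\rangle^{-4}\Big)^2\le Cr^\kappa,$$
provided $\lambda\le\kappa$. ∎

**Splitting.** Crossings arise as follows. Let $\omega,\omega'$ be two different paths of a network, and let $U\subset\mathbb Z^4$. Apply (2.5) with $A=\lambda1_UL_{\omega'}$, and cut both paths by (2.4). The factor $1-e^{-I_U(\omega,\omega')}$ becomes exactly a sum $\lambda\sum_{z\in U}$ over the position of a new vertex, with weight
$$e^{-I(\omega_1,\omega_2)-I_U(\omega_1,\omega_3)-I_U(\omega_2,\omega_3)-I(\omega_3,\omega_4)}.\tag{4.2}$$
Here $\omega_1,\omega_2$ are the pieces of $\omega'$ before and after the cut, and $\omega_3,\omega_4$ are those of $\omega$. A leg is cut into an edge and a leg.

If $\Lambda_r(z)\subset U$, then (4.2) is at most the crossing weight $W_r(z)$. The weight of a previously marked vertex can only increase if we reduce its radius, or replace a cut arm by the piece attached to that vertex.

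## 5. The running coupling

**Proposition 7.** *There is an absolute constant $M$ such that $q(r)\le M/\log r$ for $1<r\le\xi$. Since also $q\le\lambda$, we have $q(r)\le C\bar g(r)$ in this range.*

*Proof.* Write $q_t=q(e^t)$. We first show that, for $\tau$ larger than an absolute constant and $3\tau\le t\le\log\xi$,
$$q_{t-2\tau}-q_t\ \ge\ c_1\tau\,q_{t-2\tau}^2-C_1\tau^2q_{t-3\tau}^3-C_1\tau^2\varepsilon,\qquad\varepsilon=e^{2\kappa t-\tau}.\tag{5.1}$$

Let $r_i=e^{t-(3-i)\tau}$ for $0\le i\le3$, and let $U=\Lambda_{r_3}(0)\setminus\Lambda_{r_2}(0)$. For a crossing at $0$ with four legs, of which $\omega,\omega'$ form an interacting pair,
$$Z(r_1)-Z(r_3)\ge\int W_{r_1}(0)\big(1-e^{-I_U(\omega,\omega')}\big).$$
Split at a new vertex $v$, and keep only the $v$ with $2r_2\le\langle v\rangle\le r_3/2$. For these, $\Lambda_{r_1}(v)\subset U$. The new network has two edges from $0$ to $v$, and two legs at each of $0$ and $v$. In terms of its arms, the integrand equals
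$$W_{r_1}(0)\,W_{r_1}(v)\prod e^{-I_V(\alpha,\beta)}.$$
The product has a bounded number of factors, each of one of three types:

- (a) $\alpha$ is a leg at $v$, $\beta$ is another path, and $V=\Lambda_{r_1}(0)$;
- (b) $\alpha,\beta$ are the two edges, and $V=U\setminus\Lambda_{r_1}(v)$;
- (c) $\alpha$ is an edge, $\beta$ is a leg at $v$, and $V$ is $U\setminus\Lambda_{r_1}(v)$ or $\mathbb Z^4\setminus\Lambda_{r_1}(v)$.

Type (a) is what remains of the old weight at $0$. Types (b) and (c) are what remains of (4.2).

Use $\prod e^{-I_V}\ge1-\sum(1-e^{-I_V})$. By Lemma 6 and the lower bound in (2.3), the term $1$ contributes at least $\langle v\rangle^{-4}(cZ(r_1)^2-C\varepsilon)$.

In each subtracted term, split again at a vertex $z\in V$. The resulting network has $\prod_\ell\langle\ell\rangle^{-2}=\langle v\rangle^{-4}k(z)$, where $k(z)$ is the product of one factor for $\alpha$ and one for $\beta$. This factor is $\langle z\rangle^{-2}$ for a leg at $0$, it is $\langle z-v\rangle^{-2}$ for a leg at $v$, and it is $\langle v\rangle^2\langle z\rangle^{-2}\langle z-v\rangle^{-2}$ for an edge. In particular,
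$$k(z)\le C(\langle z\rangle^{-4}+\langle z-v\rangle^{-4}).$$
We divide the sites $z\in V$ into three classes.

*Sites in $\Lambda_{r_1}(0)$.* These occur only in types (a) and (c), where $k(z)\le C\langle v\rangle^{-2}\langle z\rangle^{-2}$. So the sum of $k$ over them is at most $C(r_1/r_2)^2\le C\varepsilon$. Here we bound all weights by $1$.

*Other sites with $\Lambda_{r_0}(z)\not\subset V$.* These lie within $r_0$ of the boundary of $\Lambda_{r_1}(v)$, $\Lambda_{r_2}(0)$ or $\Lambda_{r_3}(0)$. The shell of radius $r_i$ has at most $Cr_0r_i^3$ sites, and $k\le Cr_i^{-4}$ on it. So the sum of $k$ is at most $Cr_0/r_1\le C\varepsilon$. Again we bound all weights by $1$.

*The remaining sites.* These occur only in types (b) and (c), and they satisfy $\langle z\rangle,\langle z-v\rangle\ge r_1$. The integrand is at most $W_{r_0}(0)W_{r_0}(v)W_{r_0}(z)$. By Lemma 6, its integral is at most $C\langle v\rangle^{-4}k(z)(Z(r_0)^3+\varepsilon)$. The sum of $k$ over these sites is at most $C\tau$, since $k(z)\le Cr_3^2\langle z\rangle^{-6}$ when $\langle z\rangle\ge r_3$.

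Altogether,
$$Z(r_1)-Z(r_3)\ge\lambda\sum_{2r_2\le\langle v\rangle\le r_3/2}\langle v\rangle^{-4}\big[cZ(r_1)^2-C\lambda\tau Z(r_0)^3-C\tau\varepsilon\big].$$
The sum of $\langle v\rangle^{-4}$ lies between $c\tau$ and $C\tau$. Multiplying by $\lambda$ proves (5.1).

Now let $M=5/c_1$. Choose $\sigma\in(0,\frac16]$ with $8C_1\sigma M^2\le1$, and require $\kappa\le\sigma/4$. Suppose that $sq_s>M$ for some $s\in(0,\log\xi]$, and let $t$ be the infimum of such $s$. By monotonicity $q_t\ge M/t$, so $t\ge M/\lambda$ is large. With $\tau=\sigma t$, the definition of $t$ gives
$$\frac Mt\le q_t\le q_{t-2\tau}\le(1+3\sigma)\frac Mt,\qquad q_{t-3\tau}\le\frac{2M}t.$$
Then (5.1) yields
$$\frac{3\sigma M}t\ge\frac{5\sigma M}t-\frac{\sigma M}t-C_1t^2e^{-\sigma t/2}.$$
This is false for $t\ge M/\lambda$ when $g$ is small. ∎

We also need to know that $\Gamma(r)$ varies slowly.

**Proposition 8.** *We have $\Gamma\ge c(1+\log_+\xi)^{-C}$. If $\xi\ge1$, then $\Gamma(\xi^{1/8})\le C\Gamma$.*

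*Proof.* From $1-e^{-I}\le I$ and (2.3), for $1\le r\le\infty$,
$$1-\Gamma(r)\le\lambda\sum_{z\in\Lambda_r(0)}G(z)^2\le C\lambda(1+\log_+\min(r,\xi)).\tag{5.2}$$

Next let $4\le4s\le r\le r'\le\infty$ with $r\le\xi$, and put $U=\Lambda_{r'}(0)\setminus\Lambda_r(0)$. For a joint with two legs,
$$\Gamma(r)-\Gamma(r')=\int W_r(0)\big(1-e^{-I_U(\omega,\omega')}\big).$$
Split at $v\in U$. If $\Lambda_s(v)\subset U$, apply Lemma 6 with radius $s$ and $R=\langle v\rangle$. The other $v$ lie in at most two shells of width $s$, and contribute at most $C\lambda s/r$. Summing $G(v)^2$ by (2.3), we get
$$\Gamma(r)-\Gamma(r')\le C\,\Gamma(s)q(s)\Big(1+\log\frac{\min(r',\xi)}r\Big)+C\lambda\frac{s^{1+2\kappa}}r.\tag{5.3}$$

Let $\sigma'\in(0,\frac12]$ be a small absolute constant, chosen below, and **fix $\kappa=\min(\sigma,\sigma')/4$.** If $\log\xi\le8/\sigma'$, then (5.2) gives $\Gamma\ge\frac12$ and we are done.

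Otherwise put $t_j=(1-\sigma')^{J-j}\log\xi$ for $0\le j\le J$, where $J\ge2$ is chosen so that $2/\sigma'\le t_0\le4/\sigma'$. Let $\gamma_j=\Gamma(e^{t_j})$ for $j<J$, and let $\gamma_J=\Gamma$. Note that $t_j-t_{j-1}=\sigma't_j\ge2$. For $2\le j\le J$, apply (5.3) with $s=e^{t_{j-2}}$ and $r=e^{t_{j-1}}$. By Proposition 7,
$$\gamma_{j-1}-\gamma_j\le CM\sigma'\gamma_{j-2}+C\lambda e^{-\sigma't_{j-1}/2}\le\tfrac18\gamma_{j-2}+2^{-j-1}.$$
The last inequality holds if first $\sigma'$ and then $g$ is small, since $t_j$ grows geometrically.

By (5.2), $\gamma_1\ge\frac12$. Induction now gives $\gamma_j\ge\frac12\gamma_{j-1}$ and $\gamma_j\ge2^{-j}$ for $1\le j\le J$. The first claim follows because $J\le C\log\log\xi$. The second follows because only boundedly many $t_j$ exceed $\frac18\log\xi$. ∎

## 6. The derivative of the two-point function

Put $\theta(m)=\bar g(1/m)^2(1+m)^{-1/2}$. The key property of this function is
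$$\int_0^\infty\theta(m)\,\frac{dm}m\le Cg.\tag{6.1}$$

**Proposition 9.** *There is a function $E=E_\nu$, invariant under the lattice symmetries, with $\sum_y\langle y\rangle^2|E(y)|<\infty$ and $\sum_yE(y)=0$, such that*
$$-\partial_\nu G=G*G*(\Gamma\delta+E).\tag{6.2}$$
*Moreover, let $x\in\mathbb Z^4$ and $\psi(y)=\langle y-x\rangle^{-3}+\langle x\rangle^{-3}$. If $\varphi$ grows at most quadratically and $|\nabla\varphi(y)|\le(1+m\langle y\rangle)^2\psi(y)$ for all $y$, then*
$$|E\cdot\varphi|\le C\,\Gamma\,\theta(m)\,m^{-1}\langle x\rangle^{-3}.\tag{6.3}$$

*Proof.* **Step 1: the expansion.** The derivative $-\partial_\nu$ inserts the duration $T=\sum_uL_\omega(u)$. By (2.4) and time reversal, this cuts the path into two paths $\omega,\omega'$ starting at $u$, with weight $e^{-I(\omega,\omega')}=1-(1-e^{-I(\omega,\omega')})$.

The term $1$ gives $G*G$. Split the other term and translate the new vertex to $0$. Call the pieces before the cut $\alpha,\alpha'$, and integrate out the pieces after it. By (4.2),
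$$-\partial_\nu G(y)=(G*G)(y)-\lambda\sum_u\iint w_{u0}(d\alpha)\,w_{u0}(d\alpha')\,e^{-I(\alpha,\alpha')}\sum_zG^A(0,z)\,G^{A'}(0,z+y),$$
where $A=\lambda(L_\alpha+L_{\alpha'})$ and $A'=\lambda L_{\alpha'}$.

With $B=0$, formula (3.1) reads
$$G^A(0,\cdot)=\sum_{n\ge0}(-1)^n\int Y_n\,(d_n*G)\,dQ_n,\qquad d_0=\delta,\quad d_n=\delta_{x_n}-\delta_{x_{n-1}}\ \ (n\ge1),$$
where $Q_0$ is a unit mass. Expand $G^{A'}$ in the same way, using primes for its chain. We obtain
$$-\partial_\nu G=G*G*\Big(\delta-\sum_{n,n'\ge0}(-1)^{n+n'}N_{nn'}\Big),$$
where
$$N_{nn'}\cdot\varphi=\lambda\sum_u\iint w_{u0}(d\alpha)\,w_{u0}(d\alpha')\,e^{-I(\alpha,\alpha')}\iint dQ_n\,dQ'_{n'}\,Y_nY'_{n'}\sum_{a,a'}d_n(a)d'_{n'}(a')\varphi(a'-a).\tag{6.4}$$
Absolute convergence is checked in Step 5.

Define $E=-\sum_{n+n'\ge1}(-1)^{n+n'}N_{nn'}$. Then $\sum_yE(y)=0$. The term $N_{00}$ is a multiple of $\delta$, and it is finite because $\sum_uG(u)^2<\infty$. Summing over $y$ and using $-\partial_\nu\chi=\chi^2\Gamma$ gives $\delta-N_{00}=\Gamma\delta$. This proves (6.2). The symmetry of $E$ follows from (6.2), because $\hat G>0$.

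**Step 2: the vertex factors.** Fix $n,n'$ with $n+n'\ge1$. Write $Y_n$ and $Y'_{n'}$ as integrals over legs $\omega_{n+1}$ and $\omega'_{n'+1}$. Use (2.4) to turn each local time in the factors $A_{i-1}(x_i)$ and $A'_{i-1}(x_i')$ into a cut. Then (6.4) becomes $\lambda^{1+n+n'}$ times a sum over at most three graphs and over the positions of their vertices. The edges are:

- a cycle made from $\alpha$ and $\alpha'$, whose vertices are $u$, $0$, and those of $x_1,x_1'$ that exist;
- for $2\le i\le n$, the two pieces $x_{i-2}x_i$ and $x_ix_{i-1}$ of $\omega_{i-1}$;
- if $n\ge1$, the *last edge* $x_{n-1}x_n$, which carries $\omega_n$;
- the corresponding edges of the primed chain.

Let $\mathcal W$ be the integral of all the exponential weights over this network, at given positions. Let $D$ be the maximum of $\langle a-b\rangle$ over pairs of vertices. The graph is 2-edge-connected, so any two vertices are joined by two edge-disjoint paths. Hence (2.3) gives
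$$\mathcal W\le\prod_\ell G(\ell)\le(1+mD)^{-4}\prod_\ell K\langle\ell\rangle^{-2}.\tag{6.5}$$

Suppose now that $\xi\ge100$, and put $r=\xi^{1/8}$ and $R=\xi^{1/2}\ge4r$. Mark three vertices.

- The vertex $u$ is a joint. Its arms are pieces of $\alpha$ and $\alpha'$.
- The vertex $0$ is a crossing. Its arms $1,2,3,4$ are pieces of $\alpha,\omega_1,\alpha',\omega_1'$, in this order.
- If $n\ge1$, the vertex $x_1$ is a crossing. Its arms $1,2$ are its two cycle edges, and its arms $3,4$ are pieces of $\omega_1,\omega_2$. If $n=0$, mark $x_1'$ in the same way instead.

Every interaction required by these marks is present in the integrand. For arms $1,2$ of the third vertex it comes from the cut. For all other pairs it appears explicitly in (6.4).

Suppose all edges have $\langle\ell\rangle\ge R$. Then the balls of radius $r$ around adjacent vertices are disjoint, so no interaction is used twice. The integrand is therefore at most the product of the three weights $W_r$, and Lemma 6 gives
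$$\mathcal W\le\Gamma(r)Z(r)^2\prod_\ell G(\ell)+C\xi^{-1/4}\prod_\ell K\langle\ell\rangle^{-2}.$$
Combine the error term with (6.5), using $\min(a,b)\le a^{7/8}b^{1/8}$.

If instead some edge $\ell_0$ has $\langle\ell_0\rangle<R$, multiply (6.5) by $(R/\langle\ell_0\rangle)^{1/8}\ge1$. Thus, for all positions,
$$\mathcal W\le C(1+mD)^{-7/2}\Big[\Gamma(r)Z(r)^2+\xi^{-1/32}+\xi^{1/16}\sum_{\ell_0}\langle\ell_0\rangle^{-1/8}\Big]\prod_\ell K\langle\ell\rangle^{-2}.\tag{6.6}$$
There are $2(n+n'+1)$ edges.

**Step 3: the test function.** Put $s=\frac12$ if $n,n'\ge1$, and $s=1$ otherwise. Let
$$\Psi=\langle x_n-x_{n-1}\rangle^s\langle x'_{n'}-x'_{n'-1}\rangle^s\sum_{i\in\{n-1,n\}}\ \sum_{i'\in\{n'-1,n'\}}\psi(x'_{i'}-x_i).$$
For a chain of length zero, its prefactor is omitted and its index takes only the value $0$. By Lemma 2(b),
$$\Big|\sum_{a,a'}d_n(a)d'_{n'}(a')\varphi(a'-a)\Big|\le C(1+mD)^2\,\Psi.\tag{6.7}$$
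When $n,n'\ge1$, this follows by applying the lemma to either of the two differences and taking the geometric mean of the results.

**Step 4: summing the diagram.** We claim that for any $m>0$, any edge $\ell_0$, and $\eta\in\{0,\frac18\}$,
$$\sum_{\text{positions}}(1+mD)^{-3/2}\,\Psi\,\langle\ell_0\rangle^{-\eta}\prod_\ell\langle\ell\rangle^{-2}\le C^{n+n'}\,\xi^{1-\eta}(1+m)^{-1/2}\langle x\rangle^{-3}.\tag{6.8}$$
First replace $D$ by the smaller quantity $D_0$, defined using only the vertices of the cycle. Say that an edge has exponent $p$ if it contributes $\langle\ell\rangle^{-p}$. Including the prefactor of $\Psi$, a last edge has exponent $2-s$.

If $n\ge2$, sum over $x_n$ using Lemma 2(a) with exponents $2$ and $4-s$. The result is at most $C$ times the same expression with $n-1$ in place of $n$. If $\ell_0$ was an edge at $x_n$, the lemma still applies, and the extra exponent $\eta$ passes to the new last edge. Repeating this for both chains reduces (6.8) to the case $n,n'\le1$, with $s$ unchanged.

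Each term of $\Psi$ now contains $\psi(z)$ or $\psi(0)$, where $z$ is one of $-x_1$, $x_1'$, $x_1'-x_1$. For a term containing $\psi(0)$, let $z$ be any of these that is defined. With $\ell$ an edge at $u$, use
$$(1+mD_0)^{-3/2}\le\xi^{3/4}\langle\ell\rangle^{-3/4}(1+m\langle z\rangle)^{-3/4}.$$
Summing over $u$ then replaces its two edges by one edge of exponent $\frac34$. Apart from $\eta$, what remains is as follows.

- With one chain, there are three parallel edges, with exponents $\frac34,2,1$.
- With two chains, after merging parallel edges there is a triangle. Its exponents are $(\frac72,\frac72,\frac34)$ or $(\frac72,\frac94,2)$, in some order. Any two of the three satisfy the hypotheses of Lemma 2(a), even after $\eta$ is added to one of them. So we can sum with the side $z$ held fixed.

In both cases the total exponent of $\langle z\rangle$ is $\frac{15}4+\eta$. We are left with $C\sum_zk(z)(\psi(z)+\psi(0))$, where
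$$k(z)=\xi^{3/4}\langle z\rangle^{-15/4-\eta}(1+m\langle z\rangle)^{-3/4}.$$
We have $\|k\|\le C\xi^{1-\eta}$ if $\xi\ge1$, and $\|k\|\le C\xi^{3/2}$ if $\xi\le1$. So (2.2) proves (6.8).

**Step 5: conclusion.** When $x=0$ we have $\Psi\ge1$. So (6.5) and (6.8) show that $\lambda^{1+n+n'}(1+mD)^2\,\mathcal W$ is summable over positions, graphs and $n+n'\ge1$. This justifies Step 1 and shows that $E$ has a finite second moment.

If $\xi<100$, then (6.5), (6.7) and (6.8) give $|E\cdot\varphi|\le C\lambda^2\xi(1+m)^{-1/2}\langle x\rangle^{-3}$. This implies (6.3), since in this range $\Gamma\ge c$ and $\lambda\le C\bar g(\xi)$.

If $\xi\ge100$, use (6.6) in place of (6.5). Since $\sum_{n+n'\ge1}\lambda^{1+n+n'}C^{n+n'}\le C'\lambda^2$, we get
$$|E\cdot\varphi|\le C\big[\Gamma(\xi^{1/8})\,q(\xi^{1/8})^2+\lambda^2\xi^{-1/32}\big]\,\xi\,\langle x\rangle^{-3}.$$
By Propositions 7 and 8, the bracket is at most $C\Gamma\bar g(\xi)^2$. ∎

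## 7. Proof of Theorem 1

Let $\rho(x)=g\delta(x)+\bar g(\langle x\rangle)^2\langle x\rangle^{-4}$. Summing over dyadic shells gives
$$\|\rho\,1_{\{\langle\cdot\rangle\ge r\}}\|\le C\bar g(r)\quad(r\ge1).\tag{7.1}$$
In particular, $\|\rho\|\le Cg$.

**Lemma 10.** *Let $\nu_0>\nu_c$ and $m_0=m(\nu_0)$. If (H) holds for all $\nu\ge\nu_0$, then there is a function $f$ such that*
$$G_{\nu_0}=S_{m_0}+G_{\nu_0}*f,\qquad|f|\le C\rho+Cg\,m_0^2S_{m_0}.\tag{7.2}$$

*Proof.* We first show that for $\nu\ge\nu_0$,
$$|(S_{m_0}*E_\nu)(x)|\le C\Gamma\theta(m)\Big[\frac1{m\langle x\rangle^3(1+m\langle x\rangle)^2}+\frac{|\Delta S_{m_0}(x)|}{m^2}\Big].\tag{7.3}$$
Let $\varphi(y)=S_{m_0}(x-y)$. If $m\langle x\rangle\le1$, then (7.3) follows directly from (6.3) and (2.1).

Otherwise, let $P$ be the discrete Taylor polynomial of $\varphi$ of degree two. This is the quadratic polynomial whose forward differences at $0$, up to order two, agree with those of $\varphi$. By (2.1), with $\psi$ as in Proposition 9,
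$$|\nabla(\varphi-P)(y)|\le C\frac{\langle y\rangle^2}{\langle x\rangle^2}\psi(y)\le\frac{C}{(m\langle x\rangle)^2}(1+m\langle y\rangle)^2\psi(y).$$
For $|y|\le|x|/2$, the first inequality uses the bound $C\langle x\rangle^{-5}$ on third differences. For other $y$ it uses $|\nabla P(y)|\le C\langle x\rangle^{-3}+C\langle y\rangle\langle x\rangle^{-4}$. So (6.3) bounds $|E\cdot(\varphi-P)|$ by the first term of (7.3).

Since $E$ is symmetric and has sum zero,
$$E\cdot P=\tfrac18\,\Delta P\sum_y|y|^2E(y).$$
We may take $\Delta P=\Delta S_{m_0}(x)$ exactly. To do so, centre the pure second differences that define $P$ at $0$. This changes the coefficients of $P$ by $O(\langle x\rangle^{-5})$, which preserves the gradient bound above. Finally, (6.3) with $x=0$ and test function $cm|y|^2$ gives $|\sum_y|y|^2E(y)|\le C\Gamma\theta(m)m^{-2}$. This proves (7.3).

Define $f=\int_{\nu_0}^\infty S_{m_0}*E_\nu\,d\nu$. By (4.1), $\Gamma\,d\nu=2m\,dm$. Therefore
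$$|f(x)|\le\frac C{\langle x\rangle^3}\int_0^\infty\frac{\theta(m)\,dm}{(1+m\langle x\rangle)^2}+C|\Delta S_{m_0}(x)|\int_0^\infty\theta(m)\frac{dm}m.$$
Split the first integral at $m=\langle x\rangle^{-1/2}$. It is at most
$$C\bar g(\langle x\rangle^{1/2})^2\langle x\rangle^{-1}+Cg^2\langle x\rangle^{-3/2}\le C\bar g(\langle x\rangle)^2\langle x\rangle^{-1}.$$
For the second term, use (6.1) and $\Delta S_{m_0}=m_0^2S_{m_0}-\delta$. This gives the bound on $f$. It also shows that the integral defining $f$ converges absolutely in $\ell^1$.

By (6.2) and (4.1), $\partial_\nu(1/\hat G_\nu-m^2)=\hat E_\nu$. Integrating and using Lemma 3,
$$\hat f=\hat S_{m_0}\big(\mu+m_0^2-1/\hat G_{\nu_0}\big)=1-\hat S_{m_0}/\hat G_{\nu_0}.$$
This is the identity in (7.2). ∎

### Closing the bootstrap

Apply $-\Delta+m_0^2$ to (7.2). This gives $h_{\nu_0}=f+h_{\nu_0}*f$. Since $\|f\|\le Cg$, we conclude from (2.2) that $\|h_{\nu_0}\|\le Cg<\epsilon_0$ whenever (H) holds on $[\nu_0,\infty)$.

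By Lemma 3, $\|h_\nu\|$ is continuous and tends to $0$ at infinity. If it ever equalled $\epsilon_0$, the largest such $\nu$ would contradict what we have just shown. Hence (H), (2.3) and (7.2) hold throughout $(\nu_c,\infty)$.

### The critical point

Let $\nu_0\downarrow\nu_c$, so that $m_0\to0$. By monotone convergence $G_{\nu_0}\uparrow G_{\nu_c}$. Hence $G_{\nu_c}(x)\le K\langle x\rangle^{-2}$ and $|\nabla G_{\nu_c}(x)|\le K\langle x\rangle^{-3}$.

In (7.2), write $f=f'+f''$ with $|f'|\le C\rho$ and $|f''|\le Cg\,m_0^2S_{m_0}$. By the Cauchy–Schwarz inequality, (2.1) and (2.3),
$$|G_{\nu_0}*f''|\le Cm_0^2\log(1/m_0)\to0.$$
Along a subsequence, $f'$ converges pointwise to some $f_c$ with $|f_c|\le C\rho$. Dominated convergence gives $G_{\nu_c}=S_0+G_{\nu_c}*f_c$.

Set $a(g)=(1-\sum_yf_c(y))^{-1}=1+O(g)$. Then
$$\frac{G_{\nu_c}(x)}{a(g)}-S_0(x)=\sum_yf_c(y)\big(G_{\nu_c}(x-y)-G_{\nu_c}(x)\big).$$
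By the gradient bound, the terms with $\langle y\rangle<\langle x\rangle^{1/2}$ contribute at most $Cg\langle x\rangle^{-5/2}$. By (2.2) and (7.1), the other terms contribute at most $C\bar g(\langle x\rangle^{1/2})\langle x\rangle^{-2}$. Both are at most $C\bar g(\langle x\rangle)\langle x\rangle^{-2}$. This proves Theorem 1. ∎
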